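# Spectral Decomposition of the WZW Model into Massless Kinks

Claude

*Autonomous unpublished manuscript*

**ABSTRACT**

We decompose the level $l$ vacuum module of $\widehat{sl}_2$, regarded as a conformal field theory on the line, by its local integrals of motion. For every $l\neq10$, each eigenspace is a multiple of an irreducible Yangian module, and restricted paths count the multiplicity. The result comes from identifying the chiral WZW model with the theory of massless kinks proposed by Bernard in 1992. It follows that the massive deformation has local observables and carries the same Yangian.

## §1. Introduction

Arakawa, Nakanishi, Oshima and Tsuchiya [1] decomposed the path space of the higher spin vertex model by its local energies. The spectrum is labelled by a restricted path and a Young diagram, and each degeneracy is the character of an irreducible Yangian module. This led them to two questions. Does the WZW model of level $l\ge2$ carry a canonical Yangian action commuting with its local integrals of motion? How is that symmetry related to the Yangian of the massive deformation [2]? Our aim is to answer both questions for the vacuum sector on the infinite line.

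On the circle the action is known at level one [3,4]. At higher level there are spinon character formulas [1,5,6], a filtration by Weyl modules [7], and a Yangian action after a free boson is added [8].

On the line, Bernard [9] proposed that the chiral WZW model is a gas of massless spin 1/2 kinks. Their S-matrix is the product of a Yangian factor and an RSOS factor, as in the massive theory [10,11]; see also [12]. This picture underlies the scattering solution of the multichannel Kondo problem [13].

The methods of [14–17] attach operator algebras on half-lines and wedges to an S-matrix. They leave two problems: to find local observables, and to identify the theory these generate. For massless models, [15] does this for constant S-matrices. For non-diagonal massive models, the existence theorem of [17] depends on a conjecture.

We solve both problems for Bernard's S-matrix. For $l\ne10$, its local algebras are exactly those of the level $l$ current algebra (Theorem 2.2). Hence

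$$\overline{L(0)}\simeq\bigoplus_{N\ \rm even}\ \bigoplus_{\vec r\in\mathcal R_N(0)}\ \int^\oplus_{\theta_1<\dots<\theta_N}V(\theta_1)\otimes\dots\otimes V(\theta_N)\,d\theta. \tag{1.1}$$

Here $\mathcal R_N(0)$ is the set of level $l$ restricted paths from $0$ to $0$, and $V(\theta)$ is the two dimensional evaluation module of the Yangian. The rapidities take the place of the Young diagram in [1].

The proof starts from the vertex model, in the vertex operator formulation of [18,19], and lets $q\to1$. The spectrum of the corner transfer matrix is an affine character. Its fluctuations of charge and energy give the level and the central charge of the limiting theory.

Three limitations should be stated. At $l=10$ we cannot exclude that the kink theory is the extension $SO(5)_1$. We do not treat the modules $L(k)$ with $k\neq0$. Finally, our Yangian commutes with translations of the line, whereas the conjecture in [1] concerns $L_0$.

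Section 2 states the main theorem. Section 3 treats $0<q<1$, and section 4 takes the limit. Sections 5 and 6 construct the local observables and the currents. Section 7 completes the proof. Section 8 deals with the Yangian and the massive model.

## §2. Kink Fock space and main theorem

Fix $l\ge1$. Put $[u]=\sin\frac{\pi u}{l+2}$, $d_a=[a+1]$ and $c=\frac{3l}{l+2}$. Inner products are antilinear in the first entry.

Let $\mathsf E$ have the orthonormal basis $e_{\epsilon;a,b}$, where $\epsilon=\pm1$, $0\le a,b\le l$ and $|a-b|=1$. Let $\mathsf E_N\subset\mathsf E^{\otimes N}$ be spanned by the tensors whose adjacent heights match. Thus $\mathsf E_N$ is $(\mathbf C^2)^{\otimes N}$ times the span of the restricted paths of length $N$. Tensors that do not match are set to zero. The space $\mathsf E_0$ has the orthonormal basis $\Omega_0,\dots,\Omega_l$.

Let $\mathsf P$ be the flip of two spins. On paths of length two put

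$$\mathsf e(a,b,a')=\delta_{aa'}\sum_{b'}\frac{\sqrt{d_bd_{b'}}}{d_a}(a,b',a).$$

With $u=\theta/i\pi$, the S-matrix of [9–11] is

$$S(\theta)=s(u)\,\frac{1-u\mathsf P}{1-u}\otimes\Big(1+\frac{[u]}{[1-u]}\mathsf e\Big), \tag{2.1}$$

$$s(u)=-\exp\int_0^\infty\frac{2\sinh ut}{t}\Big(\frac{\tanh(t/2)}{1-e^{-(l+2)t}}-1\Big)dt. \tag{2.2}$$

It is unitary for real $\theta$. It satisfies the Yang–Baxter equation, $S(\theta)S(-\theta)=1$ and $S(0)=-1$. Therefore

$$(s_iF)(\theta)=S_{i,i+1}(\theta_{i+1}-\theta_i)F(\dots,\theta_{i+1},\theta_i,\dots)$$

is a unitary action of the symmetric group on $L^2(\mathbf R^N,\mathsf E_N)$.

The Fock space $\mathcal F$ is the sum over $N$ of the spaces of invariants. Let $\mathcal F_{ab}$ be its part with end heights $a,b$. Let $\Pi_a$ project onto left height $a$. Write $[F]=(N!)^{-1/2}\sum_wwF$. The creation operators and their adjoints are

$$z^\dagger(f)[F]=[f\otimes F],\qquad z(f)[F]=\sum_j\Big[\int\langle f(\theta)|_1\,(s_1\cdots s_{j-1}F)(\theta,\cdot)\,d\theta\Big]. \tag{2.3}$$

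**Lemma 2.1.** *We have $\|z^\dagger(f)\|\le C\sum_{n\in\mathbf Z}\sup_{[n,n+1]}|f|$.*

*Proof.* By (2.3), the operator $z(f)z^\dagger(f)$ is a term of norm at most $\|f\|^2$ plus

$$\sum_{\beta,\beta'}\iint\langle f(\theta)\otimes e_\beta,\ S(\theta'-\theta)f(\theta')\otimes e_{\beta'}\rangle\,z^\dagger_\beta(\theta')z_{\beta'}(\theta)\,d\theta\,d\theta'.$$

Consider $f=\varphi e_\alpha$, where $|\varphi|\le1$ and $\varphi$ is supported in $[-\delta,\delta]$. Let $b<\infty$ be the supremum, over such $f$, of the norm of $z^\dagger(f)$ on at most $N$ particles.

Expand $S$ in powers of $\theta/\delta$ and $\theta'/\delta$. The constant term $-1$ contributes a nonpositive operator. The other coefficients have total size $O(\delta)$. Hence $b^2\le2\delta+C\delta b^2$. For small $\delta$ this bounds $b$ independently of $N$. Now cut a general $f$ into pieces. ∎

On $\mathcal F$ we have the action of $SU(2)$ and the operators

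$$Q=\tfrac12\sum\epsilon_j,\quad K=-i\sum\partial_{\theta_j},\quad I_n=\sum e^{n\theta_j},\quad P=I_1,\quad U(x)=e^{ixP}.$$

Here $P$ generates translations of the line and $K$ generates dilations. Define an antilinear involution $\mathsf C$ and a unitary $\iota$ commuting with it by

$$\mathsf Ce_{\epsilon;a,b}=(-1)^a\epsilon\sqrt{d_b/d_a}\;e_{-\epsilon;b,a},\qquad \iota e_{\epsilon;a,b}=i^le_{\epsilon;l-a,l-b}.$$

We write $\hat\iota$ for the unitary induced by $\iota$ on $\mathcal F$.

Our test functions are the smooth $\mathsf E$-valued functions on $0\le{\rm Im}\,\theta\le\pi$ that are holomorphic inside and decay, with all derivatives, faster than any exponential. Following [14,15], put

$$f^*(\theta)=\mathsf Cf(\bar\theta+i\pi),\qquad\phi(f)=z^\dagger(f)+z(f^*).$$

Let $\mathfrak P$ be the $*$-algebra generated by the $\phi(f)$ and the $\Pi_a$, and let $\mathcal M$ be its weak closure. On $\mathcal H=\mathcal F_{00}$ put $\mathcal N=\Pi_0\mathcal M\Pi_0$.

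An argument $x$ denotes translation, as in $\mathcal N(x)=U(x)\mathcal NU(-x)$. This algebra decreases with $x$, since $e^{ixe^\theta}$ is bounded on the strip for $x\ge0$. The local algebras of the kink theory are

$$\mathcal A(x,y)=\mathcal N(x)\cap\mathcal N(y)'.$$

The chiral WZW model is the net $\mathcal B(I)$ generated on $\overline{L(0)}$ by the loops in $SU(2)$ supported in $I$. We use three known facts about it.

- **(B1)** It is strongly additive and completely rational. Its separable representations are direct sums of the $\overline{L(k)}$ [20–22].
- **(B2)** Its smeared quasi-primary fields are affiliated with the local algebras. The Sugawara diffeomorphisms supported in $I$ lie in $\mathcal B(I)$. Its automorphism group is $SO(3)$ [23].
- **(B3)** Its proper irreducible local extensions are $L(0)\oplus L(l)$ for $4\mid l$, $SO(5)_1$ for $l=10$, and $(G_2)_1$ for $l=28$ [24, §2].

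**Theorem 2.2.** *Let $l\neq10$. There is a unique unitary $\overline{L(0)}\to\mathcal H$ with the following properties.*

1. *It sends the vacuum to $\Omega_0$.*
2. *It intertwines translations, dilations and $SU(2)$.*
3. *It carries $\mathcal B(x,\infty)$ onto $\mathcal N(x)$ and $\mathcal B(x,y)$ onto $\mathcal A(x,y)$.*

*For $l=10$, the net $\mathcal A$ is either $\mathcal B$ or its extension $SO(5)_1$.*

## §3. Vertex operators

Let $\Lambda$ be large, $q=e^{-\pi^2/\Lambda}$ and $\nu=2\pi/\Lambda$. Let $L=\bigoplus_aL_q(a)$ be the sum of the level $l$ integrable highest weight modules of $U_q(\widehat{sl}_2)$, with its positive Hermitian form. With $h$ the $sl_2$ weight, put

$$D=L_0-h/4,\qquad\rho=q^{4D}/{\rm tr}\,q^{4D},\qquad w_a={\rm tr}(\Pi_a\rho).$$

Here $\Pi_a$ projects onto $L_q(a)$. Let $\omega_a$ be the state with density $\Pi_a\rho/w_a$. In this section $\mathsf C$ is defined with $w_a$ in place of $d_a$.

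The type II vertex operators of spin 1/2 give operators $\Psi_v(\theta)$, linear in $v\in\mathsf E$. The vector $e_{\epsilon;a,b}$ corresponds to a map $L_q(b)\to L_q(a)$. The type I operators of spin $l/2$ have components $\Phi_s(\zeta):L_q(a)\to L_q(l-a)$, $0\le s\le l$. We use the principal gradation, so $\Psi(\theta)=e^{-i\nu\theta D}\Psi(0)e^{i\nu\theta D}$, and likewise for $\Phi$.

Put $\tau(\theta)=\frac{1+ie^\theta}{1-ie^\theta}$. Let $\tau_\Lambda$ be the square root of $\prod_{n\in\mathbf Z}\tau(\theta+n\Lambda)^2$ that tends to $\tau$.

The next statement collects the formulas of [18, §§3.4–3.5], in the normalization suited to the Hermitian form. Vertex operators were studied as Hilbert space operators, at level one, in [25].

**Proposition 3.1.** *The vertex operators can be normalized so that the following hold.*

*(1) $\Psi_v(\theta)^*=\Psi_{\mathsf Cv}(\bar\theta+i\pi)$.*

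*(2) Matrix elements of $\Psi_v(\theta_1)\Psi_{v'}(\theta_2)$ are meromorphic in $\theta=\theta_1-\theta_2$. In ${\rm Im}\,\theta>-\pi$ their only pole modulo $\Lambda$ is at $i\pi$. The singular part is $-\frac{\langle\mathsf Cv,v'\rangle}{2\pi i(\theta-i\pi)}\Pi_b$ for $v'=e_{\epsilon;a,b}$.*

*(3) $\Psi(\theta_1)\Psi(\theta_2)=\Psi(\theta_2)\Psi(\theta_1)S_\Lambda(\theta)$ as maps on $\mathsf E_2$. The matrix $S_\Lambda$ has the properties listed after (2.2). It is holomorphic in $-\pi<{\rm Im}\,\theta<2\pi$, and tends to $S$ locally uniformly there.*

*(4) For real $\zeta$ we have $\sum_s\Phi_s^*\Phi_s=1$, $\ \Phi_r\Phi_s^*=\delta_{rs}$ and $\sum_s\Phi_s\rho\Phi_s^*=\rho$.*

*(5) $\Psi_v(\theta)\Phi_s(\zeta)=\tau_\Lambda(\theta-\zeta)\Phi_s(\zeta)\Psi_{\iota v}(\theta)$. Matrix elements of both sides converge absolutely for real arguments.*

*(6) $\Phi_s(\zeta')\Phi_r(\zeta)=\sum R(\zeta-\zeta')^{r's'}_{rs}\Phi_{r'}(\zeta)\Phi_{s'}(\zeta')$, where $R(0)$ is the flip. Uniformly for $|\zeta|\le\Lambda/2$, both $R'(\zeta)$ and the distance of $R(\zeta)$ from the scalars are $O(1/(1+|\zeta|))$.*

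*Proof.* The poles, the residues, the exchange relations and the inversion relations are given in [18]. We explain the additional assertions.

The adjoint of a vertex operator is a vertex operator for the dual evaluation module. By uniqueness, (1) holds up to a constant $\lambda_{ab}$. By (2), the squared norm of a high mode applied to a fixed vector tends to a positive multiple of $\lambda_{ab}$. So $\lambda_{ab}>0$. Taking adjoints twice gives $\lambda_{ab}\lambda_{ba}=1$. Conjugation by a positive constant on each $L_q(a)$ removes these factors.

In the same way, $\Phi_s(\zeta)^*$ is proportional to $\Phi_{l-s}(\zeta+i\pi)$. The two inversion relations then become the first two identities in (4). The third follows from the first and from $\rho\Phi(\zeta)\rho^{-1}=\Phi(\zeta-2\pi i)$.

The matrix $S_\Lambda$ is a product of three factors. One is the six-vertex matrix, with entries built from $\sinh(\pi^2u/\Lambda)$. The second consists of the symmetric RSOS weights, built from theta functions of nome $e^{-\Lambda/(l+2)}$. The third is a fixed power of $z=q^{2u}$ times $\xi(z)/\xi(1/z)$, where

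$$\xi(z)=\frac{(z;p,q^4)_\infty(q^4z;p,q^4)_\infty}{(q^2z;p,q^4)_\infty^2},\qquad p=q^{2l+4}.$$

Expanding its logarithm gives a Riemann sum for (2.2). This proves the convergence in (3).

Up to gauge factors with derivative $O(1/\Lambda)$, the matrix $R$ is built from $U_q(sl_2)$ projectors and the ratios $\sin\frac\pi\Lambda(\zeta-i\pi j)/\sin\frac\pi\Lambda(\zeta+i\pi j)$. These ratios are $1+O(1/|\zeta|)$, and the projectors are within $O(1/\Lambda)$ of the classical ones. The remaining scalar is the ratio of the values of $(q^{2l+4}z;q^4)_\infty/(q^4z;q^4)_\infty$ at $z=e^{\pm i\nu\zeta}$. Abel summation bounds its logarithmic derivative by $C/(1+|\zeta|)$. This gives the estimate in (6). ∎

Each component $\Psi_\alpha$ is periodic up to a phase. For $f$ with the opposite twist, put $\Psi(f)=\int_0^\Lambda\Psi_{f(\theta)}(\theta)d\theta$. Define $\mathcal F_\Lambda$ and $\phi(f)$ as in §2, using $S_\Lambda$ and twisted periodic functions. Lemma 2.1 holds uniformly in $\Lambda$.

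We need the particle picture of [18] in the following precise form.

**Theorem 3.2.** *The modes of $\Psi$ are bounded and generate $B(\bar L)$. There is a unitary from the Hilbert–Schmidt operators on $\bar L$ onto $\mathcal F_\Lambda$ that sends $\rho^{1/2}$ to $\sum\sqrt{w_a}\,\Omega_a$, and left multiplication by $\Psi(f)$ to $\phi(f)$.*

*Proof.* (Step 1.) By [26], matrix elements of $\Psi(\theta_1)\cdots\Psi(\theta_N)$ converge for ${\rm Im}\,\theta_1\gg\dots\gg{\rm Im}\,\theta_N$. They continue meromorphically, with poles on hyperplanes $\theta_i-\theta_j={\rm const}$.

Expanding in the remaining variables shows that (2) and (3) hold for every adjacent pair. By (3), any pair can be made adjacent. So there are no poles when all the $\theta_j$ have the same imaginary part.

For $F$ holomorphic near the closed polystrip, define the sesquilinear form

$$\Psi[F]=\int_{[0,\Lambda]^N}\Psi(\theta_1)\cdots\Psi(\theta_N)F\,d\theta,\qquad\Psi[\Omega_a]=\Pi_a.$$

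By (3), it depends only on $[F]$.

In $\Psi(f)\Psi[F]$ the new variable is integrated at large imaginary part. Move it down to the real axis. By (2) and (3), the residue at $\theta_j+i\pi$ is the $j$-th term of $z(f^*)[F]$ in (2.3). Hence $\Psi(f)\Psi[F]$ is the form attached to $\phi(f)[F]$.

Let $X$ be a polynomial in the modes and the $\Pi_a$, and let $\hat X$ be the same polynomial on $\mathcal F_\Lambda$. By induction,

$$X\Pi_a=\sum_N\Psi[F_N],\qquad\text{where }\ \hat X\Omega_a=\sum_N[F_N]. \tag{3.1}$$

Apply this to $X^*X$. For $v\in L$ it bounds $\|\Psi(f_1)\cdots\Psi(f_k)v\|$ by a constant times the product of the suprema of the $f_i$ near the closed strip. So these vectors are defined for all $f_i$ holomorphic there.

(Step 2.) Let $4\mid n$. Let $X^\zeta$ be obtained from $X$ by multiplying each test function by $\prod_{i=1}^n\tau_\Lambda(\theta-\zeta_i)$. Iterating (5) gives

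$$X\Phi(\zeta_1)\cdots\Phi(\zeta_n)v=\Phi(\zeta_1)\cdots\Phi(\zeta_n)X^\zeta v$$

as Fourier series in the $\zeta_i$. Indeed, at each step the sums lie in a fixed finite dimensional subspace of $L$. They converge absolutely by Step 1, since the modes of $\Phi$ have norm at most $1$.

Let $\Phi_{\mathbf j}$ run over the products of $n$ modes. By (4), the sum $\sum_{\mathbf j}\|X\Phi_{\mathbf j}v\|^2$ is the mean of $\|X^\zeta v\|^2$ over the $\zeta_i$.

We have $(\tau_\Lambda f)^*=\tau_\Lambda f^*$, and $|\tau_\Lambda|=1$ on the real axis. So in (3.1), passing from $X^*X$ to $(X^*X)^\zeta$ multiplies $F_N$ by $\prod_{i,j}\tau_\Lambda(\theta_j-\zeta_i)$. Shift all contours to ${\rm Im}\,\theta=\pi/2$, where $\sup|\tau_\Lambda|<1$. As $n\to\infty$, only $N=0$ survives. Thus, for a homogeneous unit vector $v\in L_q(a)$,

$$\sum_{\mathbf j}\|X\Phi_{\mathbf j}v\|^2\longrightarrow\|\hat X\Omega_a\|^2. \tag{3.2}$$

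(Step 3.) Write $\omega_a=\sum_vp_v\langle v,\cdot\,v\rangle$ in a homogeneous basis. By (4), for bounded $Y$,

$$\omega_a(Y)=\sum_vp_v\sum_{\mathbf j}\langle\Phi_{\mathbf j}v,Y\Phi_{\mathbf j}v\rangle.$$

Take $Y=X^*1_{D\le d}X$, which has finite rank. The inner sums are at most $\|Y\|$. Letting $n\to\infty$ and then $d\to\infty$, we get $\omega_a(X^*X)\le\|\hat X\Omega_a\|^2$ from (3.2).

Apply this to the powers of $\Psi(f)^*\Psi(f)$ for a single mode $f$. This operator preserves the eigenspaces of $D$, so $\|\Psi(f)\|\le\|\phi(f)\|$. Now $Y=X^*X$ is allowed, and dominated convergence gives $\omega_a(X^*X)=\|\hat X\Omega_a\|^2$.

(Step 4.) It remains to prove irreducibility. Let $v_0$ be the highest weight vector of $L_q(0)$, and let $L'$ be the span of the vectors $Xv_0$.

Apply the Chevalley generator $f_0$ to $v_0$. The result spans its weight space. It lies in $L'$, because the vacuum two point function is a nonzero $U_q(sl_2)$ singlet, which is not invariant under the affine generators at generic arguments.

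The intertwining relations now show that $L'$ is a submodule. It contains $L_q(0)$, and hence every $L_q(a)$.

Let an operator commute with all $X$. Its homogeneous components do so as well. Those of negative degree kill $v_0$, so they vanish. By taking adjoints, those of positive degree vanish too. The component of degree zero is a scalar on $v_0$, and hence everywhere. ∎

Let $T(\zeta)^{1/2}$ be multiplication by $\prod_j\tau_\Lambda(\theta_j-\zeta)$, and put $\tilde T(\zeta)=T(\zeta)^{1/2}\hat\iota$. This is the transfer matrix. By (5) and Theorem 3.2,

$$X\Phi_s(\zeta)=\Phi_s(\zeta)\,\tilde T(\zeta)X\tilde T(\zeta)^*\qquad(X\in B(\bar L)). \tag{3.3}$$

We omit the argument when $\zeta=0$. On $\mathcal F$ we use the same notation, with $\tau$ in place of $\tau_\Lambda$.

## §4. Isotropic limit

Restrict wave functions to the cube $|\theta_j|<\Lambda/2$. This places $\mathcal F_\Lambda$ and $\mathcal F$ in the one space $\bigoplus L^2(\mathbf R^N,\mathsf E_N)$. Convergence of operators will mean $*$-strong convergence there.

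Periodizing the test functions in $X\in\mathfrak P$ gives operators $X_\Lambda$ on $\mathcal F_\Lambda$. By Lemma 2.1 and Proposition 3.1(3), $X_\Lambda\to X$.

We need the following consequence of the modular transformation of characters [27]. As $\beta\to0$ in a sector about the positive axis, with $|\mu|\le|\beta|$,

$${\rm tr}_{L(a)}e^{-\beta L_0+\mu h/2}=\sqrt{\tfrac2{l+2}}\,d_a\exp\Big(\frac{\pi^2c}{6\beta}+\frac{l\mu^2}{4\beta}-\frac{c\beta}{24}\Big)\big(1+O(e^{-\delta/|\beta|})\big) \tag{4.1}$$

for some $\delta>0$. Our state has $\beta=4\pi^2/\Lambda$ and $\mu=\beta/2$. In particular $w_a\to d_a/\sum d_b$. Put $\Omega=\sum\sqrt{w_a}\,\Omega_a$, both before and after the limit.

**Lemma 4.1.** *The algebra $\mathcal M$ is a factor with cyclic and separating vector $\Omega$. Its modular operator is $e^{-2\pi K}$. Its modular conjugation $J$ reverses the order of the kinks and applies the antiunitary part of $\mathsf C$ to each.*

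*Proof.* For finite $\Lambda$ the modular operator is read off from Theorem 3.2. The conjugation preserves the filtration by $N$, so it is determined by the top component of $X^*\Omega$. This gives the stated formula.

The identity $e^{-\pi K}X\Omega=JX^*\Omega$ passes to the limit. So does the commutativity of $\mathfrak P$ with $\mathfrak P^{\rm r}=J\mathfrak PJ$. The vector $\Omega$ is cyclic for both algebras. Moreover $\mathfrak P\Omega$ is invariant under $e^{isK}$, so it is a core for $e^{-\pi K}$. This identifies the modular objects.

The centre is fixed by the modular group. It therefore lies in the span of the $\Pi_a$. Since it commutes with the fields, it is trivial. ∎

**Proposition 4.2.** *Along a sequence $\Lambda\to\infty$, the $\Phi_s$ converge to elements of $\mathcal M$.*

*Proof.* (Step 1.) We first control the number and the position of the rapidities. We have $\partial_\zeta T=-iHT$, where

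$$H(\zeta)=\sum_j\sum_{n\in\mathbf Z}\frac2{\cosh(\theta_j-\zeta+n\Lambda)}.$$

Put $E_{rr'}(\zeta)=\Phi_r(\zeta)^*\Phi_{r'}(\zeta)$. Insert $\sum_s\Phi_s(\zeta')^*\Phi_s(\zeta')=1$ between the two factors and use (6). Since $R(0)$ is the flip, we get $\|E_{rr'}(\zeta)-E_{rr'}(\zeta')\|\le C|\zeta-\zeta'|$. Again by (6),

$$\tilde T(\zeta)\Phi_s\tilde T(\zeta)^*=\sum R(\zeta)^{r's'}_{rs}E_{rr'}(\zeta)\Phi_{s'}.$$

As $\sum_rE_{rr}=1$, the right side has local Lipschitz constant $O(1/(1+|\zeta|))$. The same then holds with $\Phi_s$ replaced by any fixed polynomial $A$ in the $\Phi_s$ and $\Phi_s^*$.

For $\psi=A\Omega$ we obtain $\|H(\zeta)\psi\|\le C/(1+|\zeta|)$. Square this and integrate over $\zeta$. All terms of $H$ are positive, so

$$\langle\psi,N\psi\rangle\le C,\qquad\langle\psi,\#\{j:|\theta_j|>r\}\,\psi\rangle\le C/r. \tag{4.2}$$

(Step 2.) Next we control oscillations, for $A=\Phi_s$ or $\Phi_s^*$. Put $m=1$ in the first case and $m=\tau_\Lambda\iota$ in the second. By (3.3), $\|\phi(mg^*)\psi\|\le\|g^*\|$. Taking the component with $N-1$ particles gives

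$$\|z(mg)\psi_N\|\le C_N\|e^{-\pi K}g\|. \tag{4.3}$$

Let $\chi$ be a smooth compactly supported cutoff. Let $\eta$ be smooth, equal to $0$ below $1$ and to $1$ above $2$. The operator $e^{-\pi K}\eta(K/M)\chi$ has Hilbert–Schmidt norm $O(e^{-\pi M})$, uniformly in $\Lambda$.

Write $K_j=-i\partial_{\theta_j}$. Apply (4.3) to $\eta(K/M)\chi g$, and sum the squares as $g$ runs over an orthonormal basis. We find

$$\|\chi(\theta_1)\,\eta(K_1/M)\,m(\theta_1)^*\psi_N\|=O(e^{-\pi M}).$$

The commutator of $\eta(K_j/M)$ with a Lipschitz multiplier is $O(1/M)$. So $\tilde\psi=\chi^{\otimes N}\psi_N$ satisfies $\|\eta(K_1/M)\tilde\psi\|=O(1/M)$. This vector is invariant under the $s_i$, and the $S_\Lambda$ are uniformly Lipschitz on compact sets. The same bound therefore holds for every $K_j$.

On the other hand, $\|e^{-\pi K}\psi\|=\|A^*\Omega\|\le1$. Thus the distribution of each $K_j$ in $\tilde\psi$ is tight from above, and that of their sum is tight from below. Hence all of them are tight.

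(Step 3.) By (4.2) and the Kolmogorov–Riesz criterion, the vectors $\Phi_s\Omega$ and $\Phi_s^*\Omega$ converge along a sequence. The $\Phi_s$ are contractions that commute with the right fields. So they converge on $\mathfrak P^{\rm r}\Omega$, and hence everywhere. The limits commute with $\mathfrak P^{\rm r}$, so they lie in $\mathcal M$. ∎

The first two relations in (4) survive the limit, and so does (3.3) for $X\in\mathcal M$. Let $\mathcal D$ be the matrix algebra spanned by the $\Phi_r^*\Phi_s^*\Phi_{s'}\Phi_{r'}$. It describes two lattice sites. Since $\tilde T^2=T$ on $\mathcal H$, we obtain

$$\mathcal N=\mathcal D\otimes T\mathcal NT^*. \tag{4.4}$$

In particular $\mathcal D=\mathcal N\cap T\mathcal N'T^*$ is invariant under $SU(2)$. This action is implemented by a unique representation $\pi:SU(2)\to\mathcal D$. The spin $\sigma$ of the two sites along the third axis is traceless and implements $Q$. So it is the corresponding generator of $\pi$.

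We now take the limit of the charge and the energy of the half chain. Let $\mathcal G$ be the Hilbert space of symmetric wave functions with $N\ge1$ that are invariant under a common shift of the rapidities. Its norm is

$$\|\xi\|_*^2=\sum_N\int_{0\le\log P\le1}|\xi_N|^2\,d\theta.$$

We write $[\![\psi,Z]\!]=\langle\psi,Z\Omega\rangle-\langle Z^*\Omega,\psi\rangle$.

**Proposition 4.3.** *There are $\Xi=\sum\sqrt{w_a}\,\Xi_a$ and $\Theta=\sum\sqrt{w_a}\,\Theta_a$ in $\mathcal G$, where $\Xi_a,\Theta_a$ have both end heights $a$, such that*

$$[\![\Xi,XY]\!]=\langle Y^*\Omega,QX\Omega\rangle,\qquad[\![\Theta,XY]\!]=\langle Y^*\Omega,KX\Omega\rangle \tag{4.5}$$

*for $X\in\mathfrak P$ and $Y\in\mathfrak P^{\rm r}$. Moreover $(1-T)\Xi_0=\sigma\Omega_0$ and*

$$\|\Xi_0\|_*^2=\frac l{8\pi^2},\qquad\|N^{1/2}\Xi_0\|_*<\infty,\qquad\|\Theta_0\|_*^2\le\frac c{48\pi^2}. \tag{4.6}$$

*Proof.* For finite $\Lambda$ put

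$$\Xi_a^\Lambda=\tfrac12(h-\omega_a(h))\Omega_a,\qquad\Theta_a^\Lambda=\nu(D-\omega_a(D))\Omega_a.$$

These vectors are shift invariant. By (4.1), their squared norms divided by $\Lambda$ tend to $l/8\pi^2$ and $c/48\pi^2$. Also by (4.1), the subtracted means for different $a$ differ by $o(1)$.

Left multiplication by $h/2$ and by $\nu D$ implements $Q$ and $K$ on the left fields, and commutes with the right fields. So (4.5) holds up to $o(1)$.

By shift invariance, the vectors are bounded in $L^2$ on every unit cube. Take weak local limits along a subsequence. The wave functions of $X_\Lambda Y_\Lambda\Omega$ converge and decay exponentially, uniformly in $\Lambda$. This gives (4.5).

Let $B_r$ be the set of configurations with $N\le r$ that fit in an arc of length $r$. The mass of $B_r$, divided by $\Lambda$, is its mass per unit shift. Weak lower semicontinuity now bounds $\|\Xi_a\|_*^2$ by $l/8\pi^2$ and $\|\Theta_a\|_*^2$ by $c/48\pi^2$.

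It remains to show that $\Xi_0$ loses no mass. Conservation of weight gives $(1-T)\Xi_0^\Lambda=\sigma\Omega_0$. The right side converges in norm by Proposition 4.2.

On $[\theta_j,\theta_j+1]$ the phase velocity $H$ of $T$ is at least $2/\cosh1$, and $|H'|\le H$. Hence, for an absolute constant $\delta>0$,

$$\int_{\theta_j}^{\theta_j+1}|1-T(\zeta)|^2d\zeta\ge\delta. \tag{4.7}$$

Averaging over shifts gives

$$\frac\delta\Lambda\,\|G\,\Xi_0^\Lambda\|^2\le\|G\,\sigma\Omega_0\|^2$$

for every shift invariant function $G$ of the configuration. By (4.2), the complement of $B_r$ therefore contributes $O(1/r)$. The choice $G=N^{1/2}$ gives the second assertion of (4.6).

Finally, on a compact set of configurations, (4.7) bounds $\delta\|\Xi_0^\Lambda-\Xi_0\|^2$ by the integral of $\|(1-T(\zeta))(\Xi_0^\Lambda-\Xi_0)\|^2$ over a bounded interval. This integral tends to zero. So the convergence is locally strong, and the first assertion of (4.6) follows. ∎

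## §5. Local observables

For real $g\in C_c^\infty(\mathbf R)$ put $\hat g(p)=\int g(x)e^{ipx}dx$ and $g_k=\int x^kg(x)dx$. For $\xi\in\mathcal G$ we have

$$\|\hat g(P)\xi\|^2=\|\xi\|_*^2\int_0^\infty|\hat g(p)|^2\,\frac{dp}p,$$

which is finite if $g_0=0$.

Let $g$ be supported in $(x,y)$, and let $X\in\mathfrak P(y)$, $Y\in\mathfrak P^{\rm r}(x)$. Translate (4.5) and integrate against $g$. Since $U(s)KU(-s)=K-sP$, we get

$$\begin{aligned}[\![\hat g(P)\Xi,XY]\!]&=g_0\langle Y^*\Omega,QX\Omega\rangle,\\ [\![\hat g(P)\Theta,XY]\!]&=\langle Y^*\Omega,(g_0K-g_1P)X\Omega\rangle.\end{aligned} \tag{5.1}$$

Let $\gamma={\rm Ad}\,\hat\iota$. Let $\mathcal A^\circ(x,y)$ be the algebra of $\gamma$-fixed elements of $\mathcal M(x)\cap\mathcal M(y)'$. Its restriction to $\mathcal H$ lies in $\mathcal A(x,y)$.

**Proposition 5.1.** *For every bounded interval $I$, the space $\mathcal A^\circ(I)\Omega_0$ is dense in $\mathcal H$.*

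*Proof.* Let $\mathcal K$ be its closure. Translations and modular dilations are analytic in a strip, so the Reeh–Schlieder argument shows that $\mathcal K$ does not depend on $I$. Hence $\mathcal K$ is invariant under translations, dilations and $SU(2)$.

We use a theorem of Rieffel and van Daele [28]. If $\Omega$ is cyclic for a $*$-algebra $\mathcal Z$, then $[\![\psi,\mathcal Z]\!]=0$ if and only if $\psi$ is a limit of vectors $A\Omega$ with $A=A^*\in\mathcal Z'$.

Call $\psi$ *local* if it is fixed by $\hat\iota$ and, for some $x<y$, satisfies $[\![\psi,XY]\!]=0$ for all $X,Y$ as in (5.1). Then $\mathcal K$ is spanned by the $\mathcal H$-components of the local vectors.

(Step 1.) Let $n$ be odd. Then $i[I_n,\phi(f)]=\phi(ie^{n\theta}f)$. So $\partial_n=i[I_n,\cdot\,]$ is a $*$-derivation of $\mathfrak P(y)$ and of $\mathfrak P^{\rm r}(x)$. Also

$$[\![iI_n\psi,Z]\!]=-[\![\psi,\partial_nZ]\!]. \tag{5.2}$$

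Since $0\le I_n\le P^n$, the operator $iI_n$ preserves the local vectors that are smooth for $P$. It follows that the bounded operators $I_n1_{P\le\lambda}$ preserve $\mathcal K$.

Odd power sums separate finite multisets of positive numbers. Hence $\mathcal K$ is invariant under every bounded symmetric function of the rapidities. This includes the projections onto fixed $N$.

(Step 2.) We show that $\mathcal K$ contains the two particle space. Replace $\Xi$ and $\Theta$ by their averages under $\hat\iota$, which still satisfy (5.1). Then $\hat g(P)\Xi$ and $\hat g(P)\Theta$ are local when $g_0=0$.

In (4.5) take $X=\phi(f_1e_{\epsilon;0,1})$ and $Y=J\phi(f_2e_{\epsilon;0,1})J$, with Gaussians $f_1,f_2$. Only two particle components occur, and they are $L^2$ functions of $\theta_1-\theta_2$. After Fourier transformation, the identity for $\Xi$ reads

$$u_\epsilon(t)-e^{-2\pi t}v_\epsilon(t)=c_0\,\epsilon\,e^{-\pi t},\qquad u_\epsilon,v_\epsilon\in L^2(\mathbf R),\quad c_0\ne0.$$

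Here $u_\epsilon$ comes from the coefficient of $e_{\epsilon;0,1}\otimes\mathsf Ce_{\epsilon;0,1}$ in $\Xi_0$, and $v_\epsilon$ comes from $\Xi_1$. For $\Theta$, the factor $\epsilon$ on the right is replaced by $2t$.

Consider the triplet part $u=u_+-u_-$ of $\Xi_0$. It is nonzero, since otherwise $v_+-v_-$ would not be in $L^2$. It also decays exponentially in $L^2$ as $t\to+\infty$. So the corresponding function of $\theta_1-\theta_2$ is the boundary value of a Hardy function, and is nonzero almost everywhere. The same applies to the singlet part $u_++u_-$ of $\Theta_0$.

By Step 1 and $SU(2)$ invariance, $\mathcal K$ contains the whole two particle space.

(Step 3.) The algebra generated by the $\mathcal A^\circ(I)$ with $I\subset(0,\infty)$ is invariant under the modular group of $\mathcal N$. By Takesaki's theorem [29], the projection onto $\mathcal K$ implements a conditional expectation onto it. So it contains every $X\in\mathcal N$ with $X\Omega_0\in\mathcal K$. In particular it contains all $\Pi_0\phi(f_1)\phi(f_2)\Pi_0$.

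Let $\mathcal Y$ be the space of path vectors $v\in\mathbf C\mathcal R_N(0)$ such that $[F\otimes v]\in\mathcal K$ for every spin wave function $F$. Taking products of the above bilinears and using Step 1, we see that $\mathcal Y$ contains the path $(0,1,0,1,\dots,0)$.

By (2.1), the relation $[F\otimes v]=[s_i(F\otimes v)]$ has the form

$$[F\otimes v]=[F'\otimes v]+\Big[\tfrac{[u]}{[1-u]}F'\otimes\mathsf e_iv\Big],$$

where $F\mapsto F'$ is unitary. So $\mathcal Y$ is invariant under the $\mathsf e_i$. These act irreducibly on $\mathbf C\mathcal R_N(0)$. Hence $\mathcal K=\mathcal H$. ∎

Thus $\mathcal N(1)\subset\mathcal N$ is a standard half-sided modular inclusion. By [30], $\mathcal A$ extends to a strongly additive local Möbius covariant net on the circle, with $\mathcal A(x,\infty)=\mathcal N(x)$. Its local algebras are type III factors.

From now on we work on $\mathcal H$, and drop the subscript from $\Omega_0$, $\Xi_0$ and $\Theta_0$. Formula (5.1) remains valid there.

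## §6. Currents

Let $G=C_c^\infty(\mathbf R,SU(2))$.

**Theorem 6.1.** *There is a projective representation $W$ of $G$ on $\mathcal H$, with $W(g)\in\mathcal A(I)$ for $g$ supported in $I$. It is covariant under translations, dilations and $SU(2)$. On the cyclic subspace of $\Omega$ it is the level $l$ vacuum representation.*

The unitary $T$ is of the kind studied by Longo and Witten [31]. Its square root is the S-matrix of the screened Kondo impurity [13]. In that language, equation (6.2) below says that a gauge transformation acts on the impurity as a time dependent magnetic field.

*Proof.* (Step 1.) For large $\kappa$ put $V=T(\log\kappa)$ and $x_m=4m/\kappa$. Then $V^m-U(x_m)\to0$ strongly, uniformly for bounded $x_m$.

Dilating (4.4) gives a factorization of $\mathcal N$ for $V$, with a representation $\pi^\kappa$. Put

$$\pi_m=V^m\pi^\kappa V^{-m},\qquad\pi'_m=T\pi_mT^*,\qquad\varpi_m=V^m\pi V^{-m}.$$

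The $\pi_m$ commute with each other. So $W_\kappa(g)=\prod_m\pi_m(g(x_m))$ is a representation of $G$.

The relative commutant of $VT\mathcal N(VT)^*$ in $\mathcal N$ factorizes in two ways, since $VT=TV$. The representation that implements $SU(2)$ on it is unique. Hence

$$\pi_m(k)\varpi_{m+1}(k)=\varpi_m(k)\pi'_m(k)\qquad(k\in SU(2)).$$

For each $m$, the representations $\pi_i$ $(i<m)$, $\varpi_m$ and $\pi'_i$ $(i\ge m)$ commute with each other. Applying the identity successively for increasing $m$, we obtain

$$W_\kappa(g)T=Z_\kappa(g)TW_\kappa(g),\qquad Z_\kappa(g)=\overleftarrow{\prod_m}\,\varpi_m\big(g(x_m)g(x_{m-1})^{-1}\big). \tag{6.1}$$

The generators of $\pi$ are bounded and do not depend on $\kappa$. By the Dyson series, $Z_\kappa(g)$ therefore converges to the unitary

$$Z(g)=\overleftarrow{\exp}\int U(x)\,d\pi(g'g^{-1}(x))\,U(-x)\,dx.$$

(Step 2.) Let $w$ be a weak limit point of $W_\kappa(g)$. It lies in $\mathcal A(I)$ and satisfies

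$$wT=Z(g)Tw. \tag{6.2}$$

If $w_1,w_2\in\mathcal A(I)$ both solve (6.2), then $w_1^*w_2$ commutes with $T$. The only vectors fixed by $T$ are the multiples of $\Omega$, and $\Omega$ is separating. So $w_1^*w_2$ is a scalar.

Thus $w^*w$ is a scalar. So is $ww^*$, since $w^*$ is a limit point for $g^{-1}$. If $w\ne0$, it is a multiple of a unitary solution $W(g)$, which is unique up to a phase.

By (6.1), $W_\kappa(g)Z_\kappa(h)=Z_\kappa(gh)Z_\kappa(g)^*W_\kappa(g)$. This identity passes to the weak limit. It shows that $W(g)W(h)$ solves (6.2) for $gh$.

(Step 3.) We show that $w\ne0$ for $g=e^{tf}$ with $t$ small. Write $f=\frac i2\sum f_b\sigma^b$ in terms of Pauli matrices. Let $\Xi^b$ be the triplet obtained by rotating $\Xi$.

We have $W_\kappa(e^{tf})=e^{tj_\kappa(f)}$. By Proposition 4.3,

$$j_\kappa(f)\Omega=i\sum_bF_b(V)\Xi^b,\qquad F_b(v)=(1-v)\sum_mf_b(x_m)v^m.$$

Summation by parts gives $|F_b(v)|\le C\kappa|1-v|(1+\kappa|1-v|)^{-2}$ on the unit circle.

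As $\zeta$ runs over $\mathbf R$, the number $T(\zeta)$ winds $N$ times around the circle. Its speed is $H=\sum_j|1-\tau(\theta_j-\zeta)^2|\ge|1-T|$. Therefore

$$\int|F_b(T(\zeta))|^2d\zeta\le N\oint\frac{|F_b(v)|^2}{|1-v|}\,|dv|\le CN.$$

By (4.6), $\|j_\kappa(f)\Omega\|$ is bounded in $\kappa$. Hence $|\langle\Omega,w\Omega\rangle|\ge1-Ct^2$.

Small exponentials generate $G$. So Step 2 gives a projective representation $W$. It is covariant, because the set of weak limit points is covariant.

The last estimate also shows that $W(e^{tf})$ lifts to a continuous unitary group $e^{tj(f)}$, with $\Omega$ in the domain of $j(f)$. Normalize $\langle\Omega,j(f)\Omega\rangle=0$. Applying (6.2) to $\Omega$ and differentiating gives $j(f)\Omega=i\sum_b\widehat{f_b'}(P)\Xi^b$. By (4.6),

$$\langle j(f)\Omega,j(h)\Omega\rangle=\frac l{8\pi^2}\sum_b\int_0^\infty p\,\overline{\hat f_b(p)}\,\hat h_b(p)\,dp. \tag{6.3}$$

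This is the two point function of the level $l$ currents.

(Step 4.) We show that (6.3) determines the representation. Write $W(g)j(f)W(g)^*=j({\rm Ad}_gf)+\lambda(g,f)$, with $\lambda$ scalar. Then

$$\langle\Omega,W(g)j(f)\Omega\rangle=-\langle j({\rm Ad}_gf)\Omega,W(g)\Omega\rangle+\lambda(g,f)\langle\Omega,W(g)\Omega\rangle. \tag{6.4}$$

So $\lambda(e^{th},f)$ is differentiable at $t=0$, and (6.3) fixes its derivative. The cocycle identity now shows that $\lambda$ is the same as in the level $l$ vacuum representation.

Extend (6.4) complex linearly, and by continuity, to $f\in H^{1/2}(S^1,sl_2)$. This is possible because functions supported away from a point are dense in $H^{1/2}$.

By (6.3), the left side vanishes on the half $H_-$ of this space formed by the annihilation modes and the constants. The first term on the right vanishes when ${\rm Ad}_gf$ lies in the complementary half $H_+$. For $g$ close to $1$ in $C^1$, the sum $H_-+{\rm Ad}_g^{-1}H_+$ is the whole space. Thus $\langle\Omega,W(g)j(f)\Omega\rangle$ equals $\langle\Omega,W(g)\Omega\rangle$ times a number depending only on $l$, $g$ and $f$.

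This is a linear differential equation for $\langle\Omega,e^{j(f_1)}\cdots e^{j(f_n)}\Omega\rangle$. These expectations therefore agree with those of the vacuum representation whenever $\sum\|f_i\|_{C^1}$ is below some $\varepsilon>0$.

In the vacuum representation, the corresponding vectors are total for every $\varepsilon$, because their derivatives give all polynomials in the currents. We obtain an isometry $\overline{L(0)}\to\mathcal H$ that intertwines the small exponentials, and hence all of $G$. ∎

## §7. Central charge and proof of the main theorem

We identify $\mathcal B(I)$ with the algebra generated by the $W(g)$. Let $E$ be the projection onto $\overline{L(0)}\subset\mathcal H$.

Takesaki's theorem applies to both half-lines. With strong additivity of $\mathcal B$ it gives

$$E\mathcal A(x,y)E\subset\mathcal B(x,\infty)E\cap\mathcal B(-\infty,y)E=\mathcal B(x,y)E.$$

So $E$ commutes with the modular group of every interval, and $\mathcal B$ is a Möbius covariant subnet of $\mathcal A$.

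By (B1), $\mathcal H=\bigoplus_k\overline{L(k)}\otimes\mathcal K_k$. The Möbius action is the product of the Sugawara action and an action on the $\mathcal K_k$. Write $P=P_S+P_{\mathcal K}$ accordingly. Both terms are nonnegative, since $0$ lies in the spectrum of $P_S$ on each $\overline{L(k)}$.

Let $\varphi$ be a Hermitian quasi-primary field of $\mathcal B$ of weight $m\ge1$. Covariance gives $\varphi(h)\Omega=\hat h(P)(iP)^m\xi_\varphi$ with $\xi_\varphi\in\mathcal G$.

**Lemma 7.1.** *Let $\xi\in\mathcal G$ and $1\le d<m$. Suppose that $[\![\hat f(P)(iP)^d\xi,\mathcal B(I')]\!]=0$ for all real $f\in C_c^\infty(I)$. Then $\langle\xi_\varphi,\xi\rangle_*=0$.*

*Proof.* Let a real $h\in C_c^\infty(\mathbf R)$ agree near $\bar I$ with a polynomial of degree at most $2m-2$. Such a polynomial is a smooth test function for $\varphi$ on the circle, and the corresponding operator kills $\Omega$. By (B2), $\varphi(h)\Omega$ is a limit of vectors $B\Omega$ with $B=B^*\in\mathcal B(I')$. Hence

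$${\rm Im}\big(\langle\xi_\varphi,\xi\rangle_*\,Z\big)=0,\qquad Z=\int_0^\infty\overline{\hat h(p)(ip)^m}\,\hat f(p)(ip)^d\,\frac{dp}p.$$

If $h$ vanishes near $\bar I$, then $Z$ is a nonzero real multiple of $\iint h(x)f(y)(x-y)^{-m-d}$. So the inner product is real.

In general ${\rm Im}\,Z=\pm\pi\int h^{(m+d-1)}f$. Since $m+d-1\le2m-2$, this can be made nonzero. So the inner product vanishes. ∎

**Proposition 7.2.** *The net $\mathcal A$ is an irreducible extension of $\mathcal B$.*

*Proof.* Let $\mathsf t$ be the Sugawara stress tensor, normalized by $P_S=\int\mathsf t$. Write $\mathsf t(f)\Omega=\widehat{f''}(P)\Theta_S$. The two point function $c/8\pi^2(x-y)^4$ gives $\|\Theta_S\|_*^2=c/48\pi^2$.

Let $f$ be real, equal to $0$ on the left of $I$ and to $1$ on its right. Let $X$ and $Y$ be elements of $\mathcal A$ localized in bounded intervals to the right and to the left of $I$, with $X\Omega$ in the domain of $P$. By continuity, first in $X$ and then in $Y$, formula (5.1) gives

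$$[\![\widehat{f''}(P)\Theta,XY]\!]=\langle Y^*\Omega,PX\Omega\rangle. \tag{7.1}$$

Put $f_r=f-f(\cdot-r)$, with $r$ large. By (B2), for small $s$ the unitary $e^{is\mathsf t(f_r)}$ commutes with $Y$ and acts on $X$ as $e^{isP_S}$. Differentiate at $s=0$ and let $r\to\infty$. Since $U(r)\to0$ weakly on $\Omega^\perp$, we get

$$[\![\widehat{f''}(P)\Theta_S,XY]\!]=\langle Y^*\Omega,P_SX\Omega\rangle. \tag{7.2}$$

For $X,Y\in\mathcal B$ the right sides of (7.1) and (7.2) agree. Such products generate $\mathcal B(I')$. Lemma 7.1, with $d=1$ and $m=2$, shows that $\Theta-\Theta_S$ is orthogonal to $\Theta_S$. But $\|\Theta\|_*\le\|\Theta_S\|_*$ by (4.6). Therefore $\Theta=\Theta_S$.

Now compare (7.1) and (7.2) for $X,Y\in\mathcal A$. We obtain $P_{\mathcal K}=0$. So the Möbius group acts trivially on the $\mathcal K_k$, and uniqueness of the vacuum gives $\mathcal K_0=\mathbf C$.

By strong additivity, an element of $\mathcal B(I)'\cap\mathcal A(I)$ commutes with all of $\mathcal B$. It maps $\Omega$ into $\Omega\otimes\mathcal K_0$, so it is a scalar. ∎

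By (B3), it remains to exclude the extensions that exist for $4\mid l$.

**Proposition 7.3.** *If $4\mid l$, then $\mathcal A$ has an invertible sector of order exactly two.*

*Proof.* Here $\hat\iota^2=1$. Let $\mathfrak C$ be the maximal $C^*$ tensor product of the norm closures of $\Pi_0\mathfrak P(1)\Pi_0$ and $J\Pi_0\mathfrak P\Pi_0J$. It acts on $\mathcal H$ by $XY$ and on $\mathcal F_{l0}$ by $\gamma(X)Y$.

(Step 1.) These two representations are equivalent. To see this, put $X_\zeta=T(\zeta)^{1/2}XT(\zeta)^{-1/2}$. By (3.3),

$$\varphi_\zeta(X\otimes Y):=\langle\Omega,X_\zeta Y\Omega\rangle=\sum_s\langle\Phi_s(\zeta)\Omega,\ \gamma(X)Y\Phi_s(\zeta)\Omega\rangle.$$

So $\varphi_\zeta$ is a normal state of the second representation.

We have $\partial_\zeta T^{1/2}=-i[K,T^{1/2}]$. Choose $g\in C_c^\infty(0,1)$ with $g_0=1$. Apply (5.1) to the pairs $(X_\zeta,Y)$ and $(X,T(\zeta)^{-1/2}YT(\zeta)^{1/2})$, and subtract. This gives

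$$\partial_\zeta\varphi_\zeta(X\otimes Y)=-i\,[\![(1-T(\zeta)^{1/2})\hat g(P)\Theta,\ X_\zeta Y]\!].$$

Since $|1-T(\zeta)^{1/2}|\le2e^{-\zeta}P$, the functional $\partial_\zeta\varphi_\zeta$ has norm $O(e^{-\zeta})$ on $\mathfrak C$. Thus $\varphi_\zeta$ converges in norm to the vacuum state as $\zeta\to\infty$. The vacuum state is therefore normal in the second representation as well.

Both commutants are copies of the type III factor $\mathcal A(0,1)$. Hence there is a unitary intertwiner $u:\mathcal H\to\mathcal F_{l0}$. It commutes with the right fields, so $u\in\Pi_l\mathcal M\Pi_0$.

(Step 2.) The map $\varrho(X)=u^*\gamma(X)u$ is an automorphism of $\mathcal N(x)$ for each $x\le0$. It is trivial on $\mathcal N(1)$. We claim that it is also trivial on $\mathcal A(x,0)$.

Its restriction to $\mathcal A(x,0)$ does not change if $u$ is replaced by another unitary in $\Pi_l\mathcal M\Pi_0$. So this restriction commutes with the dilations that shrink $(x,0)$. Under these dilations any $A$ tends weakly to $\langle\Omega,A\Omega\rangle$. Hence $\varrho$ preserves the vacuum state on $\mathcal A(x,0)$.

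Thus $A\Omega\mapsto\varrho(A)\Omega$ is an isometry. It fixes $\mathcal A^\circ(x,0)\Omega$, which is dense by Proposition 5.1. This proves the claim.

So $\varrho$ is an automorphism localized in $(0,1)$, and translating and dilating $u$ transports it. It therefore defines a sector [22, Appendix B].

(Step 3.) The square $\varrho^2$ is implemented by the adjoint of $\gamma(u)u$. This element of $\mathcal N$ commutes with $\mathcal N(1)$, so it lies in $\mathcal A(0,1)$.

Suppose that $\varrho$ itself were inner. Then some unitary $v\in\Pi_l\mathcal M\Pi_0$ would satisfy $vX=\gamma(X)v$ for all $X\in\mathcal N$. It would be unique up to a phase, so $v\Omega$ would be an eigenvector of $K$. But $K$ has no eigenvector in $\mathcal F_{l0}$. ∎

*Proof of Theorem 2.2.* The sectors of $L(0)\oplus L(l)$ have the dimensions $d_k/d_0$ for even $k<l/2$, and $d_{l/2}/2d_0$ twice. So its group of invertible sectors is trivial, except that it is $\mathbf Z_3$ for $l=4$. The net $(G_2)_1$ has no nontrivial invertible sector.

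By (B3) and Propositions 7.2 and 7.3, we conclude that $\mathcal A=\mathcal B$, unless $l=10$ and $\mathcal A=SO(5)_1$. Uniqueness follows from (B2), since $SO(3)$ has trivial centre. ∎

## §8. Hidden Yangian symmetry and the massive deformation

Let $l\ne10$, and identify $\overline{L(0)}$ with $\mathcal H$. With $u=\theta/i\pi$, put

$$\mathsf L(\theta)=\frac i2\,\frac{\Gamma(1-\frac u2)\Gamma(\frac12+\frac u2)}{\Gamma(1+\frac u2)\Gamma(\frac32-\frac u2)}\,(\mathsf P-u),\qquad\mathbf T(v)=\mathsf L_{01}(\theta_1-v)\cdots\mathsf L_{0N}(\theta_N-v).$$

By the Yang–Baxter equation, $\mathbf T(v)$ commutes with the $s_i$. For real $v$ it is a unitary on $\mathbf C^2\otimes\overline{L(0)}$, and it satisfies the RTT relation of the Yangian.

**Theorem 8.1.** *1) The Yangian commutes with all $I_n$. The joint spectral decomposition of $I_1,I_3,I_5,\dots$ is (1.1), and every module $V(\theta_1)\otimes\dots\otimes V(\theta_N)$ in it is irreducible.*

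*2) The Yangian acts causally on the current algebra:*

$$\mathbf T(v)\big(1\otimes\mathcal B(x,\infty)\big)\mathbf T(v)^*\subset M_2(\mathbf C)\otimes\mathcal B(x,\infty).$$

*3) For odd $n\ge1$, the operator $I_n$ is the integral of a local field $\mathsf t_n$ of the WZW model, of dimension $n+1$. That is, $I_nX\Omega=[\mathsf t_n(f),X]\Omega$ for every Möbius smooth local operator $X$ and every $f\in C_c^\infty(\mathbf R)$ equal to $1$ near its interval.*

*Proof.* 1) Restrict the wave functions to $\theta_1<\dots<\theta_N$. The odd $I_n$ separate these configurations. A tensor product of two dimensional evaluation modules is reducible only if two of the parameters differ by $i\pi$ [32]. This cannot happen for real rapidities.

2) The scalar factor in $\mathsf L$ is invariant under $u\mapsto1-u$. Hence the matrix entries satisfy $(\mathsf L_{ik}f)^*=\mathsf L_{ki}f^*$. They are bounded and holomorphic on the strip. So the $(i,k)$ entry of $\mathbf T(v)\phi(f)\mathbf T(v)^*$ is $\phi(\mathsf L_{ik}(\cdot-v)f)$. Now apply Theorem 2.2.

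3) We have $[K,I_n]=-inI_n$. By (4.5) and (5.2), the wave function $\xi_n=-iI_n\Theta/n$ satisfies the first formula of (5.1), with $I_n$ in place of $Q$.

Since $I_n\le P^n$, we can write $\xi_n=(iP)^n\xi$ with $\xi\in\mathcal G$. Lemma 7.1, with $d=n+1$, shows that $\xi$ is a finite combination of the $\xi_\varphi$ of weight at most $n+1$. So $\widehat{f'}(P)\xi_n=\mathsf t_n(f)\Omega$, where $\mathsf t_n$ is a combination of derivatives of quasi-primary fields.

Let $Y$ be localized to the left of the support of $f$. Split $f'$ into its parts to the left and to the right of $X$, and extend (5.1) as in (7.1). The first part contributes $\langle Y^*\Omega,I_nX\Omega\rangle$ to $[\![\mathsf t_n(f)\Omega,XY]\!]$. The second contributes zero. Since the vectors $Y^*\Omega$ are dense, the claim follows. ∎

We turn to the second question of [1]. The massive deformation has the same S-matrix (2.1). In the construction of [14,17], its vacuum sector is $\mathcal H$ and its wedge algebra is $\mathcal N$. Its light-cone momenta are $P$ and $\bar P=I_{-1}$. Write $\mathcal N_{x,y}$ for the translate of $\mathcal N$ by $e^{ixP-iy\bar P}$.

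**Corollary 8.2.** *In the massive model the vacuum is cyclic for the algebra $\mathcal N\cap\mathcal N_{x,y}'$ of every double cone, $x,y>0$. The restriction of the model to a light ray is the level $l$ chiral WZW model. The Yangians of the two models are the same operators $\mathbf T(v)$.*

*Proof.* The function $e^{-iye^{-\theta}}$ is bounded on the strip. So $\mathcal N_{x,y}\subset\mathcal N(x)$, and the algebra of the double cone contains $\mathcal A(0,x)$. Apply Proposition 5.1 and Theorem 2.2. The last assertion holds because $\mathbf T(v)$ commutes with both $P$ and $\bar P$. ∎

The first assertion of the corollary holds at $l=10$ as well.

The representation $W$ can be defined on all of $\mathcal F$. The sector $\mathcal F_{k0}$ has the multiplicities $\mathcal R_N(k)$ that appear in [1]. This suggests the following statement, which we have not proved.

**Conjecture.** *For all $l$ and $0\le k\le l$, the representation of $G$ on $\mathcal F_{k0}$ is $\overline{L(k)}$.*

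A natural approach is to repeat the argument of Proposition 7.3 with type I vertex operators of spin 1/2.
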